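\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\e}{\mathrm{e}}
\newcommand{\vr}{\mathrm{v}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\emb}{\mathrm{emb}}
\newcommand{\ve}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\ol}{\overline}

\title{Supersaturation via edge-gluing without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Call a bipartite graph $H$ $\alpha$-supersaturated if every $n$-vertex graph with $pn^2\ge Cn^{1+\alpha}$ edges contains $\Omega(p^{\e(H)}n^{\vr(H)})$ copies of $H$. Jin, Longbrake and Yepremyan showed that gluing two such graphs along an edge preserves this property, provided that the two ways of gluing give the same graph. We extend their theorem to arbitrary thresholds and to repeated gluing along vertices and edges, and we replace the symmetry condition by a weaker one. With no condition at all, we show that every gluing of connected $\alpha$-supersaturated graphs is $\frac{1+\alpha}{2}$-supersaturated up to logarithmic factors.

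We also prove that some loss in the exponent is then unavoidable. We construct a $\frac12$-supersaturated graph $H$ with $\ex(n,H)=\Theta(n^{3/2})$ whose Zarankiewicz number is $\Omega(n^{3/2+\ve})$. This disproves a conjecture of Erd\H{o}s and Simonovits from 1984 and the gluing conjecture of Dong, Gao and Liu.
\end{abstract}

\section{Introduction}

The \emph{Tur\'an number} $\ex(n,H)$ is the largest number of edges in an $H$-free graph on $n$ vertices. For bipartite $H$ its order of magnitude is rarely known, so one would like to understand how it responds to simple operations such as gluing two graphs together. Two edges can be identified in two ways. An argument of Kupavskii, Polyanskii, Tomon and Zakharov~\cite{KPTZ} shows that the Tur\'an exponent does not increase if both outcomes are forbidden.

Prescribing the outcome is tied to the Zarankiewicz problem. A \emph{bigraph} is a bipartite graph with designated left and right sides, and $\ol H$ denotes the bigraph $H$ with its sides exchanged. We write $\emb(H,G)$ for the number of embeddings (injective homomorphisms) of $H$ into $G$. For bigraphs, $N(H,G)$ counts the embeddings that preserve sides. The \emph{Zarankiewicz number} $z(n,n,H)$ is the largest number of edges in a bigraph $G$ with $n$ vertices on each side and $N(H,G)=0$.

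\begin{conjecture}[Erd\H{o}s and Simonovits~\cite{Sim}, see Conjecture 2.12 in~\cite{FS}]\label{conj:z}
Every bigraph $H$ satisfies $z(n,n,H)=O(\ex(2n,H))$.
\end{conjecture}

Dong, Gao and Liu~\cite{DGL} conjectured that identifying a vertex of a bipartite graph $H_1$ with a vertex of a bipartite graph $H_2$ gives a graph with Tur\'an number $\Theta(\ex(n,H_1)+\ex(n,H_2))$. They showed that this is equivalent to Conjecture~\ref{conj:z}, and proved it when $H_1=H_2$ is connected and the two vertices lie on the same side.

We are concerned with the counting version of these questions. Throughout, $m$ is a function with $m(n)\ge n$, and the graphs being counted or glued have no isolated vertices.

\begin{definition}
A bipartite graph $H$ is \emph{$m$-supersaturated} if there are $C,\beta>0$ such that $\emb(H,G)\ge\beta p^{\e(H)}n^{\vr(H)}$ for every $n$-vertex graph $G$ with $pn^2\ge Cm(n)$ edges. When $m(n)=n^{1+\alpha}$ we say \emph{$\alpha$-supersaturated}. A bigraph $H$ is \emph{two-sided $m$-supersaturated} if the same bound holds for $N(H,G)$ and all such bigraphs $G$.
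\end{definition}

Erd\H{o}s and Simonovits~\cite{ES} conjectured that every bipartite $H$ is supersaturated at the threshold $\ex(n,H)$. This implies Sidorenko's conjecture, to which a counterexample was recently announced~\cite{OAIsid}, so the problem is to find the graphs for which it holds. Li and Szegedy~\cite{LS} proved that edge-gluing preserves Sidorenko's property. Jin, Longbrake and Yepremyan obtained the following sparse analogue.

\begin{theorem}[Theorem 1.7 in~\cite{JLY}]\label{thm:JLY}
Let $H_1,H_2$ be $\alpha$-supersaturated, where $0\le\alpha<1$, and fix an edge in each. There are $C,\beta>0$ such that in every $n$-vertex graph with $pn^2\ge Cn^{1+\alpha}$ edges, at least one of the two graphs $F$ formed by identifying these edges has $\beta p^{\e(F)}n^{\vr(F)}$ or more embeddings.
\end{theorem}

This shows that a specific graph is supersaturated only when the two outcomes are isomorphic. We study what happens when they are not. A bigraph $F$ is a \emph{gluing} of bigraphs $F_1,\dots,F_k$ if it is a union of side-preserving copies of them in which each copy after the first meets the union of the earlier ones in a single vertex, or in a single edge and its ends. Our first main result is the following.

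\begin{theorem}\label{thm:main}
Let $H_1,\dots,H_t$ be $m$-supersaturated graphs and let $k\ge1$. There are $C,\beta>0$ such that for every $n$-vertex graph $G$ with $pn^2\ge Cm(n)$ edges there is a family $\Sc$ of bigraphs with these properties.
\begin{enumerate}
\item $\Sc$ contains each $H_i$ with at least one choice of sides, and with every choice of sides that makes it two-sided $m$-supersaturated.
\item Every gluing $F$ of at most $k$ members of $\Sc$, with repetitions allowed, satisfies $\emb(F,G)\ge\beta p^{\e(F)}n^{\vr(F)}$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:JLY} follows by taking $t=k=2$ and $m(n)=n^{1+\alpha}$. Since one choice of sides serves all gluings at once, we also get conclusions about individual graphs.

\begin{corollary}\label{cor:main}
Let $H$ be a connected $m$-supersaturated bigraph. Every gluing of copies of $H$ and of two-sided $m$-supersaturated bigraphs is $m$-supersaturated. In particular, if $H_1,H_2$ are connected and $m$-supersaturated and one of them is two-sided, then both ways of identifying an edge of $H_1$ with an edge of $H_2$ give $m$-supersaturated graphs.
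\end{corollary}

A connected $m$-supersaturated graph is two-sided if any automorphism exchanges its sides, whether or not it fixes the glued edge. No symmetry is required, however: the usual double count shows that $K_{s,t}$ is two-sided $(1-\frac1s)$-supersaturated for all $s\le t$. As $m$ is arbitrary, the corollary also applies at the threshold $\ex(n,H)$ without assuming that this is a power of $n$. For example, if a connected bigraph with a cycle satisfies the supersaturation conjecture of~\cite{ES}, then so does every gluing of copies of it.

Our second result places no restriction on the orientation of the pieces.

\begin{theorem}\label{thm:half}
Let $F$ be any gluing of connected $m$-supersaturated bigraphs. There is a constant $C$ such that every graph $G$ with $n\ge C$ vertices and $pn^2\ge n\sqrt{m(n)}\,(\log n)^C$ edges satisfies $\emb(F,G)\ge p^{\e(F)}n^{\vr(F)}/(\log n)^C$.
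\end{theorem}

For $\alpha$-supersaturated pieces, this replaces $\alpha$ by $\frac{1+\alpha}2$. We do not know whether this value is best possible, or whether the logarithms are needed. Our third result shows that the exponent does have to increase.

\begin{theorem}\label{thm:counter}
There are a connected bigraph $H$ and a constant $\ve>0$ such that
\begin{enumerate}
\item $H$ is $\frac12$-supersaturated and $\ex(n,H)=\Theta(n^{3/2})$;
\item $z(n,n,H)=\Omega(n^{3/2+\ve})$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:counter}
For this $H$, every gluing $F$ of $H$ and $\ol H$, at a vertex or along an edge, has $\ex(n,F)=\Omega(n^{3/2+\ve})$.
\end{corollary}

Thus Conjecture~\ref{conj:z} and the conjecture of Dong, Gao and Liu are false. Moreover, when $H_1=H_2=H$, one of the two graphs in Theorem~\ref{thm:JLY} is $\frac12$-supersaturated and the other is not. So ``at least one'' cannot be replaced by ``both'' there, and two-sidedness cannot be dropped from Corollary~\ref{cor:main}, even for graphs that satisfy the supersaturation conjecture.

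The idea behind Theorem~\ref{thm:counter} is that $H$ embeds with a given orientation if typical two-edge paths with ends on the left have at least the codegree of those with ends on the right. In every host this holds for one of the two orientations. We then build a host in which it fails badly for the other.

\section{Notation and Preliminary results}

Logarithms are natural. Subgraphs of a host graph are spanning, and we identify them with their edge sets. Deleting the edges at vertices of small degree, one vertex at a time, gives the following standard fact.

\begin{lemma}\label{lem:mindeg}
Every $n$-vertex graph $G$ has a subgraph with at least $\e(G)/2$ edges in which all non-isolated vertices have degree at least $\e(G)/2n$.
\end{lemma}

Fix an integer $h\ge1$. For bigraphs $H,G$ and edges $f\in E(H)$, $e\in E(G)$, let $r_G(H,f;e)$ be the minimum, over sets $U\subseteq V(G)\setminus e$ of size at most $h$, of the number of side-preserving embeddings of $H$ into $G$ that send $f$ to $e$ and avoid $U$. Our cleaning lemma compares these robust counts with ordinary ones.

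\begin{lemma}\label{lem:clean}
Every $E\subseteq E(G)$ has a subset $E'$ with $|E'|\ge4^{-h-1}|E|$ such that
\[
N(H,E')\le\sum_{e\in E'}r_G(H,f;e)\quad\text{and}\quad N(\ol H,E')\le\sum_{e\in E'}r_G(\ol H,f;e).
\]
\end{lemma}

\begin{proof}
For $e\in E$, let $U_e$ be the union of two sets attaining the minima in $r_G(H,f;e)$ and $r_G(\ol H,f;e)$. Choose $W\subseteq V(G)$ uniformly at random, and put $e$ in $E'$ if $e\subseteq W$ and $U_e\cap W=\emptyset$. This has probability at least $2^{-2-2h}$, so some $W$ gives the required size. An embedding into $E'$ has its image in $W$. If it sends $f$ to $e$, it therefore avoids $U_e$.
\end{proof}

Let $F$ be a gluing of $F_1,\dots,F_k$ with $\vr(F)\le h$, in which $\ell$ of the attachments are at vertices. Let $f_1$ be any edge of $F_1$, and for $j\ge2$ let $f_j$ be an edge of $F_j$ containing its attachment to the earlier pieces. Counting vertices and edges gives
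\begin{equation}\label{eq:exponents}
pn^2\,(pn)^{\ell}\prod_{j=1}^kp^{\e(F_j)-1}n^{\vr(F_j)-2}=p^{\e(F)}n^{\vr(F)}.
\end{equation}

\begin{lemma}\label{lem:build}
Let $G_1\subseteq\dots\subseteq G_{k+1}$ be bigraphs and let $d\ge2h$. Suppose that for each $j\le k$, all non-isolated vertices of $G_j$ have degree at least $d$, and $r_{G_{j+1}}(F_j,f_j;e)\ge a_j$ for all $e\in E(G_j)$. Then $N(F,G_{k+1})\ge\e(G_1)(d/2)^{\ell}a_1\cdots a_k$.
\end{lemma}

\begin{proof}
There are at least $\e(G_1)a_1$ embeddings of $F_1$ into $G_2$. Suppose the first $j-1$ pieces are embedded in $G_j$. If $F_j$ is attached along an edge, let $e\in E(G_j)$ be its image. If it is attached at a vertex, let $e$ be any of the at least $d-h\ge d/2$ edges of $G_j$ from the image of that vertex to an unused vertex. Taking $U$ to be the set of used vertices outside $e$, we get at least $a_j$ ways to add $F_j$ inside $G_{j+1}$ with $f_j$ sent to $e$.
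\end{proof}

The next lemma controls both orientations at once.

\begin{lemma}\label{lem:product}
Let $H$ be a connected $m$-supersaturated bigraph. There are $C,\beta>0$ such that every $n$-vertex bigraph $G$ with $pn^2$ edges and $p^2n^2\ge Cm(n)$ satisfies
\[
N(H,G)\,N(\ol H,G)\ge\beta p^{2\e(H)}n^{2\vr(H)}.
\]
\end{lemma}

\begin{proof}
Let $C_0,\beta_0$ be the supersaturation constants of $H$, and let $v=\vr(H)$ and $C=2C_0+2v$. Then $n\ge2v$. Take a uniformly random permutation $\pi$ of $V(G)$. Let $G_\pi$ consist of those edges of $G$ that $\pi$ maps to edges of $G$ with the left end going to the right side. Then $\EE[\e(G_\pi)]=\e(G)^2/(n(n-1))\ge p^2n^2$. We always have
\[
\emb(H,G_\pi)\ge\beta_0n^{v}\left(\frac{\max\{0,\e(G_\pi)-C_0m(n)\}}{n^2}\right)^{\e(H)},
\]
so Jensen's inequality gives $\EE[\emb(H,G_\pi)]\ge\beta_0n^v(p^2/2)^{\e(H)}$.

If $\varphi$ embeds $H$ in $G_\pi$, then $\varphi$ and $\pi\circ\varphi$ both embed $H$ in $G$. Since $H$ is connected, one preserves sides and the other reverses them. There are $2N(H,G)N(\ol H,G)$ ordered pairs of this kind, and each arises with probability $(n-v)!/n!\le(2/n)^v$. Comparing the two bounds proves the lemma.
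\end{proof}

For Theorem~\ref{thm:counter} we need two facts about random variables, all of which take finitely many values.

\begin{lemma}\label{lem:decouple}
Let $\xi,\zeta$ be real random variables with $\PP(\zeta\le\xi)=\theta$. If $\xi'$ has the law of $\xi$ and is independent of $\zeta$, then $\PP(\zeta\le\xi')\ge\theta^2/4$.
\end{lemma}

\begin{proof}
Assume $\theta>0$, and let $t$ be the largest value of $\xi$ with $\PP(\xi\ge t)\ge\theta/2$. Then $\PP(\xi>t)<\theta/2$, so $\PP(\zeta\le t)\ge\theta/2$. Hence $\PP(\zeta\le t\le\xi')\ge\theta^2/4$.
\end{proof}

We write $\HH$ for entropy and $I$ for mutual information. If $Z$ takes values in a finite set $S$, its \emph{deficiency} is $\Delta_S(Z)=\log|S|-\HH(Z)$.

\begin{lemma}\label{lem:entropy}
Let $Z$ have law $\nu$ on a set $S$ of size $s\ge2$.
\begin{enumerate}[(a)]
\item If $g:S\to[0,\infty)$ and $g(Z)>0$ always, then $\EE\log g(Z)\le\Delta_S(Z)+\log\big(\frac1s\sum_{x\in S}g(x)\big)$.
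\item If $Y$ is a random set that always contains $Z$, then $I(Z;Y)\ge-\EE\log\nu(Y)$.
\item $\|\nu\|_2^2\le 7.4/s+2\Delta_S(Z)/\log s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), Jensen's inequality gives $\EE\log(g(Z)/\nu(Z))\le\log\sum_xg(x)$.

For (b), the law of $Z$ given $Y$ is supported on $Y$, so its relative entropy with respect to $\nu$ is at least $-\log\nu(Y)$. The average of this relative entropy is $I(Z;Y)$.

For (c), put $t_x=s\nu(x)$. Then $s\Delta_S(Z)=\sum_x(t_x\log t_x-t_x+1)$, and every summand is nonnegative. If $7.4<t_x\le s$, the summand is at least $\frac12t_x\log t_x\ge t_x^2\log s/(2s)$. So these $x$ contribute at most $2\Delta_S(Z)/\log s$ to $\|\nu\|_2^2$. The others contribute at most $7.4/s$.
\end{proof}

\section{Proofs of Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal P$ be the set of all bigraphs obtained by choosing sides for some $H_i$. Put $R=|\mathcal P|$, $h=k\max_i\vr(H_i)$ and $\gamma=4^{-h-k-2}$. Let $G_0\subseteq G$ be a bigraph with at least $pn^2/2$ edges. Call $P\in\mathcal P$ \emph{scarce} in $G'\subseteq G_0$ if $N(P,G')<\eta p^{\e(P)}n^{\vr(P)}$, where $\eta>0$ is a constant. Note that $\emb(H_i,G')$ is the sum of $N(P,G')$ over the choices $P$ of sides for $H_i$. Hence, for large $C$ and small $\eta$, the bigraphs that are not scarce in $G'$ have property 1 whenever $\e(G')\ge\gamma^Rpn^2/2$.

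Start with $G'=G_0$. As long as $G'$ has a subgraph with at least $\gamma\,\e(G')$ edges in which more members of $\mathcal P$ are scarce, replace $G'$ by that subgraph. Scarcity passes to subgraphs, so this stops within $R$ steps. Let $\Sc$ be the set of members of $\mathcal P$ that are not scarce in the final $G'$. Then property 1 holds, and no member of $\Sc$ is scarce in any subgraph of $G'$ with at least $\gamma\,\e(G')$ edges.

Let $F$ be a gluing of $F_1,\dots,F_{k'}\in\Sc$ with $k'\le k$, and put $a_j=\eta p^{\e(F_j)-1}n^{\vr(F_j)-2}$. Starting from $G_{k'+1}=G'$, we construct $G_j\subseteq G_{j+1}$ with $\e(G_j)\ge\e(G_{j+1})/4$. Let $E$ be the set of edges $e$ of $G_{j+1}$ with $r_{G_{j+1}}(F_j,f_j;e)<a_j$. If $|E|\ge\e(G_{j+1})/2$, then Lemma~\ref{lem:clean} gives $E'$ with $|E'|\ge\gamma\,\e(G')$ and $N(F_j,E')<pn^2a_j$. This makes $F_j$ scarce in $E'$, which is impossible. So we may delete $E$ and apply Lemma~\ref{lem:mindeg} to obtain $G_j$.

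The non-isolated vertices of each $G_j$ have degree at least $d=4^{-k}\e(G')/n=\Omega(pn)$. Since $pn\ge C$, we have $d\ge2h$ for large $C$. Lemma~\ref{lem:build} and~\eqref{eq:exponents} now give property 2.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Apply Theorem~\ref{thm:main} to the pieces of the gluing $F$. The family $\Sc$ contains $H$ or $\ol H$. It also contains each two-sided piece together with its reverse, since the reverse is two-sided as well. Hence $F$ or $\ol F$ is a gluing of members of $\Sc$, and these have the same underlying graph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Let $F_1,\dots,F_k$ be the pieces and let $h=\vr(F)$. We write $\gtrsim$ for an inequality that holds up to a factor $(\log n)^{O(1)}$, with exponent independent of $C$. Let $G_{k+1}\subseteq G$ be a bigraph with at least $pn^2/2$ edges.

Suppose $G_{j+1}$ has been defined and $\e(G_{j+1})\gtrsim pn^2$. For each of its edges $e$, the numbers $r_{G_{j+1}}(F_j,f_j;e)$ and $r_{G_{j+1}}(\ol{F_j},f_j;e)$ are integers between $0$ and $n^h$. By dyadic pigeonholing, there are $a_j,\bar a_j\ge0$ and a set $E$ with $|E|\gtrsim pn^2$ on which they lie in $[a_j,2a_j]$ and $[\bar a_j,2\bar a_j]$, respectively. Let $E'\subseteq E$ be given by Lemma~\ref{lem:clean}. For large $C$, Lemma~\ref{lem:product} applies to $E'$, and so
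\[
4a_j\bar a_j(pn^2)^2\ge N(F_j,E')N(\ol{F_j},E')\gtrsim p^{2\e(F_j)}n^{2\vr(F_j)}.
\]
Obtain $G_j$ from $E$ by Lemma~\ref{lem:mindeg}. Then $\e(G_j)\gtrsim pn^2$, and we continue.

Now apply Lemma~\ref{lem:build}, with $d\gtrsim pn$, to both $F$ and $\ol F$. Multiplying the two bounds and using~\eqref{eq:exponents}, we get
\[
\emb(F,G)^2\ge N(F,G_{k+1})N(\ol F,G_{k+1})\gtrsim\big(p^{\e(F)}n^{\vr(F)}\big)^2.\qedhere
\]
\end{proof}

We turn to Theorem~\ref{thm:counter}. For $Q\ge2$ and even $D\ge2$, define $H_{Q,D}$ as follows.
\begin{itemize}
\item Start with a path $uwv$.
\item For $i=1,2$, add a vertex $a_i$ and a rooted tree $T_i$ in which all leaves have depth $D$ and all other vertices have $Q$ children. Join the vertices of even depth to $u$, and those of odd depth to $a_i$. Let $L_i$ be the set of leaves.
\item For each $(x_1,x_2)\in L_1\times L_2$, add $Q$ new vertices adjacent to $x_1$ and $x_2$. These are the \emph{connectors} of the pair.
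\item For each connector $y$, add $Q$ new vertices adjacent to $y$ and $v$. These are the \emph{tips} of $y$.
\end{itemize}
The right side consists of $u$, $v$, the connectors and the tree vertices of odd depth. All other vertices are on the left. This bigraph is connected. It contains $C_4$, so $\ex(n,H_{Q,D})=\Omega(n^{3/2})$ by~\cite{Brown}. Theorem~\ref{thm:counter} therefore follows from the next two theorems.

\begin{theorem}\label{thm:upper}
Every $H_{Q,D}$ is $\frac12$-supersaturated.
\end{theorem}

\begin{proof}
Let $H=H_{Q,D}$, $h=\vr(H)$ and $\ell=Q^D$. Let $G$ have $n$ vertices and $pn^2\ge Cn^{3/2}$ edges, so that $p^2n\ge C^2$.

A \emph{stationary walk} $z_0z_1\dots$ is a simple random walk in $G$ with $\PP(z_0=x)=\deg(x)/(2pn^2)$. Its reversal and its subwalks are also stationary. Let $\kappa(x,x')$ be the sum of $1/\deg(y)$ over the common neighbors $y$ of $x$ and $x'$. Then
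\[
\PP(z_0=x,\,z_2=x')=\frac{\kappa(x,x')}{2pn^2},\qquad
\PP(z_1=y\mid z_0=x,\,z_2=x')=\frac{1}{\deg(y)\kappa(x,x')}
\]
for each common neighbor $y$. We call the latter distribution the \emph{bridge} between $x$ and $x'$. By the Markov property, a walk remains stationary when an interior vertex is resampled from the bridge between its two neighbors on the walk.

Define a law $\mu$ on quadruples $(U,X_1,X_2,V)$ of vertices of $G$ as follows. The vertex $U$ is stationary. Given $U$, the other three are independent, $X_1$ and $X_2$ are uniform neighbors of $U$, and $V$ is the end of a two-step walk from $U$. Call a quadruple \emph{good} if $\kappa(U,V)\le\kappa(X_1,X_2)$.

\begin{claim}\label{cl:good}
A $\mu$-random quadruple is good with probability at least $1/16$.
\end{claim}

\begin{proof}
Reversing a stationary walk $z_0z_1z_2z_3$ exchanges $\xi=\kappa(z_0,z_2)$ and $\zeta=\kappa(z_1,z_3)$. Thus $\theta=\PP(\zeta\le\xi\mid z_1)$ has mean at least $1/2$. Identify $z_1$ with $U$. Given this vertex, $\kappa(X_1,X_2)$ and $\kappa(U,V)$ are independent and have the conditional laws of $\xi$ and $\zeta$. By Lemma~\ref{lem:decouple}, the probability in question is at least $\EE[\theta^2]/4\ge1/16$.
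\end{proof}

We generate a random homomorphism $z\mapsto z^*$ from $H$ to $G$, one vertex at a time, using fresh randomness at each step.
\begin{enumerate}[(A)]
\item Let $u^*w^*v^*$ be a stationary walk.
\item For $i=1,2$, let $\rho_i$ be the root of $T_i$ and let $c_i$ be one of its children. Obtain $\rho_i^*,c_i^*,a_i^*$ by walking three steps from $u^*$. Then map each remaining vertex of $T_i$, parents first, using the bridge between the images of its parent and of its neighbor in $\{u,a_i\}$.
\item Map each connector of $(x_1,x_2)$ using the law of $U$ under $\mu$ given $(X_1,X_2,V)=(x_1^*,x_2^*,v^*)$.
\item Map each tip of a connector $y$ using the bridge between $y^*$ and $v^*$.
\end{enumerate}
By induction on depth, $u^*x^*y^*a_i^*$ is a stationary walk for every edge $xy$ of $T_i$ with $x$ of even depth. Given $u^*$, the images of $T_1$, $T_2$ and $v$ are independent. Hence $(u^*,x_1^*,x_2^*,v^*)$ has law $\mu$ for all $(x_1,x_2)\in L_1\times L_2$, and so does $(y^*,x_1^*,x_2^*,v^*)$ for each connector $y$ of this pair. It follows that all steps are well defined, that every $z^*$ is stationary, and that every bridge is taken between the ends of a stationary two-step walk.

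\begin{claim}\label{cl:allgood}
With probability at least $c=16^{-Q\ell^2}$, the quadruple $(y^*,x_1^*,x_2^*,v^*)$ is good for every pair $(x_1,x_2)\in L_1\times L_2$ and every connector $y$ of it.
\end{claim}

\begin{proof}
For every nonnegative function $\phi$ on $V(G)$ and any leaf $x_0\in L_i$,
\begin{equation}\label{eq:jensen}
\EE\Big[\prod_{x\in L_i}\phi(x^*)\,\Big|\,u^*\Big]\ge\EE[\phi(x_0^*)\mid u^*]^{\ell}.
\end{equation}
Indeed, given $u^*$, $a_i^*$ and the image of a non-leaf $z\in V(T_i)$, the $Q$ subtrees below $z$ are mapped independently with the same law. This includes $z=\rho_i$, because $c_i^*$ is then conditionally a bridge sample. Working up from the leaves with Jensen's inequality, the conditional expectation of the product over the $\ell_z$ leaves below $z$ is at least the $\ell_z$th power of the conditional expectation at one of them. Averaging over $\rho_i^*$ and $a_i^*$, again with Jensen's inequality, gives~\eqref{eq:jensen}.

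Let $g(X_1,X_2,V)$ be the probability under $\mu$ of being good, given $X_1,X_2,V$. The probability in the claim is the expectation of $\prod_{(x_1,x_2)}g(x_1^*,x_2^*,v^*)^Q$. Apply~\eqref{eq:jensen} to $T_1$ and then to $T_2$, each time conditioning on the other tree and on $v^*$, and following with Jensen's inequality. This gives the lower bound $(\EE_\mu[g^Q])^{\ell^2}\ge(\EE_\mu[g])^{Q\ell^2}$, which is at least $c$ by Claim~\ref{cl:good}.
\end{proof}

Put $\eta=c/(12h)$, and consider the following conditions, of which there are at most $3h$:
\begin{itemize}
\item $\deg(z^*)\ge\eta pn$, for each $z\in V(H)$;
\item $\kappa(x,x')\ge\eta p$, for each pair $x,x'$ between which a bridge is taken;
\item $\mu(V=v^*\mid X_1=x_1^*,X_2=x_2^*)\ge\eta/n$, for each $(x_1,x_2)\in L_1\times L_2$.
\end{itemize}
Each fails with probability at most $\eta$, as one sees by summing over the at most $n$, $n^2$ and $n$ offending values, respectively. So with probability at least $3c/4$ they all hold together with the event in Claim~\ref{cl:allgood}. Call such an outcome \emph{typical}.

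Let $\omega_z$ be the probability, given the earlier choices, of the value taken by $z^*$. Then $\omega_u\omega_w=1/(2pn^2)$. In a typical outcome, a walk step has $\omega_z\le1/(\eta pn)$ and a bridge step has $\omega_z\le1/(\eta^2p^2n)$. For a connector $y$, Bayes' formula and goodness give
\[
\omega_y=\frac{1}{\deg(y^*)\kappa(x_1^*,x_2^*)}\cdot\frac{\kappa(y^*,v^*)}{\deg(y^*)}\cdot\frac{1}{\mu(V=v^*\mid X_1=x_1^*,X_2=x_2^*)}\le\frac{1}{\eta^3p^2n}.
\]
Thus every $z\ne u,w$ satisfies $\omega_z\le\eta^{-3}p^{-b(z)}n^{-1}\le\tau$, where $b(z)\in\{1,2\}$ is the number of earlier neighbors of $z$ and $\tau=\eta^{-3}C^{-2}$.

The probability that $z^*$ repeats an earlier image while $\omega_z\le\tau$ is at most $h\tau$, and $u^*\ne w^*$ always. Choose $C$ so that $h^2\tau\le c/4$. Then with probability at least $c/2$ the outcome is typical and injective. Each typical outcome has probability $\prod_z\omega_z\le\eta^{-3h}p^{-\e(H)}n^{-h}$. Hence $\emb(H,G)\ge\frac c2\eta^{3h}p^{\e(H)}n^{h}$.
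\end{proof}

\begin{theorem}\label{thm:lower}
There are $Q$, $D$ and $\ve>0$ such that $z(n,n,H_{Q,D})=\Omega(n^{3/2+\ve})$.
\end{theorem}

\begin{proof}
We make no attempt to optimize the constants. Set
\[
q=10^4,\qquad K=\exp(6q^2),\qquad s=\lceil\exp(16K)\rceil,\qquad D=2s,
\]
and choose $Q$ so large that $q^s\log(Q+1)\le Q/(2s)-2\log q$.

A \emph{point} is an element of $[s]\times[q]$. A \emph{transversal} is a set with exactly one point from each column $\{j\}\times[q]$. For large $M$, put $n=\lfloor\exp(M(2\log q+\frac1{2s}))\rfloor$. Take $n$ left vertices, each labeled by a word of $M$ points, and $n$ right vertices, each labeled by a word of $M$ transversals. All letters are uniform and independent. Write $z_b$ for the $b$th letter of a vertex $z$, and $\EE_b$ for the average over $b\in[M]$. Join a left vertex $x$ to a right vertex $y$ if $x_b\in y_b$ for all $b$. This has probability $q^{-M}$.

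\begin{claim}\label{cl:host}
Some outcome $G$ has at least $n^2q^{-M}/2$ edges and the following properties.
\begin{enumerate}[(P1)]
\item If $Z$ is uniform on a set of $Q$ vertices from one side, and $\Sigma$ is the alphabet of that side, then $\EE_b\Delta_\Sigma(Z_b)\le2\log q+1/s$.
\item Distinct right vertices $y,y'$ satisfy $\EE_b|y_b\cap y'_b|\le2s/q$.
\end{enumerate}
\end{claim}

\begin{proof}
The probability that $Q$ independent uniform letters have a given empirical distribution $\nu$ is at most $\exp(-Q(\log|\Sigma|-\HH(\nu)))$. There are at most $(Q+1)^{|\Sigma|M}$ sequences of $M$ empirical distributions, and $|\Sigma|\le q^s$. So (P1) fails on a given side with probability at most
\[
n^Q(Q+1)^{q^sM}\exp\big(-QM(2\log q+1/s)\big)\le q^{-2M}.
\]
By Chernoff's bound, (P2) fails with probability at most $n^2\exp(-sM/(3q))\le q^{-2M}$. Outcomes with both properties therefore contribute at least $n^2(q^{-M}-3q^{-2M})$ to the expected number of edges.
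\end{proof}

We have $n^2q^{-M}=\Theta(n^{3/2+\ve})$ with $\ve=1/(8s\log q+2)$. Consecutive values of $M$ change $n$ by a bounded factor, so adding isolated vertices covers all large $n$. It remains to show that $N(H_{Q,D},G)=0$. Suppose otherwise, and identify the vertices of $H_{Q,D}$ with their images. We first show that the letters of the leaves are spread out.

\begin{claim}\label{cl:spread}
For $i=1,2$, let $\nu^i_b$ be the law of the $b$th letter of a uniform element of $L_i$. Then $\EE_b\|\nu^i_b\|_2^2\le8/s$.
\end{claim}

\begin{proof}
Let $Z_0,\dots,Z_D$ be a uniformly random path from the root of $T_i$ to a leaf. For even $t$, the letter $Z_{t,b}$ lies in the set $u_b$ of $s$ points. For odd $t$, it lies in the set $\Gamma_b$ of transversals containing the $b$th letter of $a_i$. In both cases this set is a $1/q$ fraction of the alphabet. Let $\Delta_t$ be the deficiency of $Z_{t,b}$ in this set, averaged over $b$, and let $I_t=\EE_bI(Z_{t,b};Z_{t+1,b})$. Apply (P1) to the children of $Z_t$. Since $\HH(Z_{t+1,b}\mid Z_{t,b})\ge\HH(Z_{t+1,b}\mid Z_t)$, we obtain
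\begin{equation}\label{eq:budget}
\Delta_{t+1}+I_t\le\log q+1/s.
\end{equation}

For a bound in the other direction, fix $b$. Let $X\in u_b$ and $Y\in\Gamma_b$ be any random variables with $X\in Y$ always. Let $\nu$ be the law of $X$ and let $\nu_{\max}$ be its largest atom. Consider a uniform $Y'\in\Gamma_b$. It contains two given distinct points of $u_b$ with probability $q^{-2}$, unless one of them lies in the column that is fixed in $\Gamma_b$. Pairs that are equal or meet this column have $\nu\times\nu$-measure at most $3\nu_{\max}$. Hence $\EE[\nu(Y')^2]\le q^{-2}+3\nu_{\max}$. Lemma~\ref{lem:entropy}(b), followed by Lemma~\ref{lem:entropy}(a), gives
\[
-2I(X;Y)\le\EE\log\big(\nu(Y)^2\big)\le\Delta_{\Gamma_b}(Y)-2\log q+3q^2\nu_{\max}.
\]
Next apply Lemma~\ref{lem:entropy}(a) to $X$, with $g=K$ at a largest atom and $g=1$ elsewhere. This yields $6q^2\nu_{\max}\le\Delta_{u_b}(X)+K/s$. Therefore
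\begin{equation}\label{eq:key}
2I(X;Y)\ge2\log q-\Delta_{\Gamma_b}(Y)-\tfrac12\Delta_{u_b}(X)-\frac K{2s}.
\end{equation}

Apply~\eqref{eq:key} to the $b$th letters of $Z_t$ and $Z_{t+1}$, average over $b$, and compare with twice~\eqref{eq:budget}. As $K/2+2\le K$, we get
\[
\Delta_{t+1}\le\tfrac12\Delta_t+K/s\quad(t\text{ even}),\qquad
\tfrac32\Delta_{t+1}\le\Delta_t+K/s\quad(t\text{ odd}).
\]
In both cases $\Delta_{t+1}\le\frac23\Delta_t+K/s$. Since $\Delta_0=\log s$, it follows that
\[
\Delta_D\le(2/3)^D\log s+3K/s\le4K/s.
\]
Lemma~\ref{lem:entropy}(c) now gives $\EE_b\|\nu_b^i\|_2^2\le7.4/s+8K/(s\log s)\le8/s$.
\end{proof}

Choose $x_1\in L_1$, $x_2\in L_2$ and $b\in[M]$ uniformly and independently. Let $J$ be the number of $i\in\{1,2\}$ with $x_{i,b}\in v_b$. Recall that $\nu^i_b$ is supported on $u_b$. The Cauchy--Schwarz inequality, Claim~\ref{cl:spread} and (P2) for the pair $u,v$ give
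\begin{equation}\label{eq:generic}
\PP(x_{1,b}=x_{2,b})\le\frac8s,\qquad
\EE[J]=\sum_{i=1}^2\EE_b\,\nu^i_b(u_b\cap v_b)\le2\sqrt{\frac8s\cdot\frac{2s}q}=\frac8{\sqrt q}.
\end{equation}

For given $x_1,x_2,b$, let $\Lambda$ be the set of transversals containing $x_{1,b}$ and $x_{2,b}$. Both points lie in $u_b$, so they are equal or lie in different columns. Accordingly, $\Lambda$ is a $1/q$ or a $1/q^2$ fraction of all transversals. Let $Y$ be a uniform connector of $(x_1,x_2)$, and let $\delta=\Delta_\Lambda(Y_b)$, a function of $x_1,x_2,b$. Applying (P1) to the connectors of each pair and using~\eqref{eq:generic}, we obtain
\begin{equation}\label{eq:delta}
\EE[\delta]\le\frac1s+\PP(x_{1,b}=x_{2,b})\log q\le\frac{1+8\log q}{s}.
\end{equation}

Put $\lambda=s/q$. The tips of a connector $y$ have their $b$th letters in $y_b\cap v_b$, so this set is nonempty. Applying (P1) to these tips gives $\EE_b[\log(sq)-\log|y_b\cap v_b|]\le2\log q+1/s$. That is,
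\begin{equation}\label{eq:tips}
\EE_b\log\big(|y_b\cap v_b|/\lambda\big)\ge-1/s\qquad\text{for every connector }y.
\end{equation}

We show that~\eqref{eq:delta} leaves too little deficiency for this. Fix $x_1,x_2,b$, and let $Y'$ be uniform in $\Lambda$. Then $|Y'\cap v_b|$ is stochastically dominated by $J+B$, where $B$ is binomial with parameters $s$ and $1/q$. The variance of $B$ is $\lambda(1-1/q)$, and its third central moment is at most $\lambda$. So $W=(J+B-\lambda)/\lambda$ satisfies
\[
\EE[W]=\frac J\lambda,\qquad \EE[W^2]\ge\frac{1-1/q}{\lambda},\qquad \EE[W^3]\le\frac{7\lambda+8}{\lambda^3}\le\frac8{\lambda^2}.
\]
Taylor's theorem gives $\sqrt{1+t}\le1+\frac t2-\frac{t^2}8+\frac{t^3}{16}$ for $t\ge-1$. Since $\lambda\ge100$, we deduce that
\[
\EE\sqrt{|Y'\cap v_b|/\lambda}\le1+\frac J{2\lambda}-\frac1{9\lambda}.
\]
By Lemma~\ref{lem:entropy}(a),
\[
\tfrac12\,\EE_Y\log\big(|Y_b\cap v_b|/\lambda\big)\le\delta+\frac J{2\lambda}-\frac1{9\lambda}.
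\]
Average over $x_1,x_2,b$, multiply by $s$, and use~\eqref{eq:generic}, \eqref{eq:delta} and~\eqref{eq:tips}. The result is
\[
-\frac12\le1+8\log q+4\sqrt q-\frac q9.
\]
For $q=10^4$ the right-hand side is less than $-600$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:counter}]
The bigraph $F$ is connected, so an embedding of $F$ into a bigraph $G$ either preserves or reverses sides. Its restriction to $H$ in the first case, and to $\ol H$ in the second, shows that $N(H,G)>0$. Hence $\ex(2n,F)\ge z(n,n,H)$, and Theorem~\ref{thm:counter} applies.
\end{proof}

\section{Acknowledgments}

Several ideas above come from earlier work. Lemma~\ref{lem:clean} is a simplified form of the random vertex sampling in the cleaning lemma of~\cite{JLY}. Passing to a subgraph in which one orientation is missing is the idea behind Theorem 1.5 of~\cite{DGL}. Intersecting a graph with a randomly permuted copy, as in Lemma~\ref{lem:product}, is a standard device. Step (B) in the proof of Theorem~\ref{thm:upper} is the conditional resampling of Wang and Yang~\cite{WY}, which builds on the branching random walks in~\cite{CKLL}. The strategy of sampling vertices from a high-dimensional product and tracking entropy along the layers of the forbidden graph comes from the counterexample to Erd\H{o}s's degeneracy conjecture in~\cite{OAIdeg}. That example gives a large Tur\'an number, whereas here the Tur\'an number must stay small while one orientation is excluded.

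\begin{thebibliography}{99}

\bibitem{Brown} W. G. Brown. On graphs that do not contain a Thomsen graph. \emph{Canad. Math. Bull.}, 9:281--285, 1966.

\bibitem{CKLL} D. Conlon, J. H. Kim, C. Lee, and J. Lee. Some advances on Sidorenko's conjecture. \emph{J. London Math. Soc.}, 98:593--608, 2018.

\bibitem{DGL} Z. Dong, J. Gao, and H. Liu. Bipartite Tur\'an problems via graph gluing. arXiv:2501.12953, 2025.

\bibitem{ES} P. Erd\H{o}s and M. Simonovits. Cube-supersaturated graphs and related problems. In \emph{Progress in Graph Theory}, Academic Press, 1984.

\bibitem{FS} Z. F\"uredi and M. Simonovits. The history of degenerate (bipartite) extremal graph problems. In \emph{Erd\H{o}s Centennial}, Bolyai Soc. Math. Stud. 25, 169--264, 2013.

\bibitem{JLY} Z. Jin, S. Longbrake, and L. Yepremyan. Supersaturation via edge-gluing. arXiv:2507.16804, 2025.

\bibitem{KPTZ} A. Kupavskii, A. Polyanskii, I. Tomon, and D. Zakharov. The extremal number of surfaces. \emph{Int. Math. Res. Not.}, 2022.

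\bibitem{LS} J. L. X. Li and B. Szegedy. On the logarithmic calculus and Sidorenko's conjecture. arXiv:1107.1153, 2011.

\bibitem{OAIsid} OpenAI. A counterexample to Sidorenko's conjecture. Preprint, September 2026.

\bibitem{OAIdeg} OpenAI. Counterexamples to the compactness and degeneracy conjectures for extremal numbers. Preprint, 2026.

\bibitem{Sim} M. Simonovits. Extremal graph problems, degenerate extremal problems, and supersaturated graphs. In \emph{Progress in Graph Theory}, Academic Press, 1984.

\bibitem{WY} L. Wang and C. Yang. The Tur\'an number of the Cartesian product of trees via star-flip. arXiv:2607.28295, 2026.

\end{thebibliography}

\end{document}
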